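\documentclass[11pt]{amsart}
\usepackage{amsfonts, amssymb, amsmath}
\usepackage[hidelinks]{hyperref}
\usepackage[utf8]{inputenc}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Qpbar}{\overline{\mathbb{Q}}_{p}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\fru}{\mathfrak{u}}
\newcommand{\frsl}{\mathfrak{sl}}
\newcommand{\frso}{\mathfrak{so}}
\newcommand{\frsp}{\mathfrak{sp}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
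\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{coro}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[subsubsection]{Definition}
\newtheorem{rema}[subsubsection]{Remark}
\newtheorem{nota}[subsubsection]{Notation}
\numberwithin{equation}{subsubsection}

\begin{document}

\title[Frobenius tori, null cones and the Shafarevich conjecture]{Frobenius tori, null cones and an application to the Shafarevich conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\to Y$ be a smooth projective family over a number field. We show that the $S$-integral points of $Y$ are not Zariski dense if the monodromy algebra is simple of classical type and its standard representation has symmetric Hodge numbers, at least five of which are non-zero. There is no condition on the number field, on the dimension of $Y$ or on the size of the Hodge numbers. The result applies, for instance, to every family of Calabi--Yau fourfolds with full orthogonal monodromy. The proof uses a crystalline Frobenius which generates a maximal torus of the global Galois group. This torus turns the local Galois representations into points of a linear representation of a Levi subgroup, and the unknown semi-simplicity of the global representations is replaced by an estimate for the null cone. As an application, we prove the Shafarevich conjecture, up to geometric isomorphism, on a dense open subset of the moduli of complete intersections of Hodge level at least $4$.
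\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Integral points and period maps}
Let $K\subseteq \C$ be a number field, $S$ a finite set of places, and $Y$ a smooth geometrically connected quasi-projective variety over $K$. Let $f:X\to Y$ be a smooth projective morphism and let $\V$ be the primitive part of $R^nf_*\Q$. If the period map of $\V$ is not constant, the Lang--Vojta conjecture predicts that the $S$-integral points of $Y$ are not Zariski dense (see \cite{JL17}). For $n=1$ this follows from the work of Faltings, \cite{Fal83}. In higher weight one half of his argument survives: the Galois representations attached to the integral points have finitely many semi-simplifications. Their semi-simplicity and the Tate conjecture, which form the other half, are not known.

Lawrence and Venkatesh, \cite{LV20}, replaced the missing half with the study of $p$-adic period maps. They proved non-density when $K=\Q$, the monodromy is the full orthogonal or symplectic group, and two inequalities between $\dim Y$ and the adjoint Hodge numbers hold, [\textit{ibid.}, Theorem 10.1]. Their method was extended to arbitrary number fields by Lawrence--Sawin and Kr\"amer--Maculan, \cite{LS}, \cite{KrM}, for families of subvarieties of abelian varieties, where twisting by characters supplies infinitely many local systems. For general families, integral points are known to be sparse, \cite{ELV23}.

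Our main result removes the inequalities and the restriction on $K$, and it allows other monodromy groups. Let $\frm$ be the Lie algebra of the Zariski closure of the monodromy of $\V_\C$. It is semi-simple, and the Hodge decomposition induces a grading on each of its simple factors. We say that a factor $\frg$ is \textit{flat} if this grading is trivial. We say that $\frg$ is \textit{wide} if it is isomorphic to $\frsl(V)$, $\frso(V)$ or $\frsp(V)$ in such a way that the element of $\frg$ defining the grading has at least five distinct eigenvalues on $V$, and opposite eigenvalues have the same multiplicity. The last condition is automatic for $\frso(V)$ and $\frsp(V)$. The representation $V$ need not occur in $\V_\C$.

\begin{theo}[Theorem \ref{main:t}]\label{intro-main:t}
Suppose that $\frm$ has a wide factor $\frg$, and that every factor isomorphic to $\frg$ as a Lie algebra is wide or flat. Then the $S$-integral points of $Y$ are not Zariski dense.
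\end{theo}

The \textit{Hodge level} of $\V$ is the largest value of $a-b$ such that $h^{a,b}(\V)\neq 0$. We say that $\V$ has \textit{full monodromy} if $\frm$ is the orthogonal or symplectic Lie algebra of the polarisation. Theorem \ref{intro-main:t} applies to every family with full monodromy and Hodge level at least $4$. This includes families of Calabi--Yau varieties of any dimension $n\geq 4$ with full monodromy, whatever their number of moduli.

\subsection{Complete intersections}
The Shafarevich conjecture for complete intersections, as formulated by Javanpeykar and Loughran in \cite{JL17}, asks for the finiteness of the set of smooth complete intersections of given type over $\calO_{K,S}$. They proved it when the Hodge level is at most $1$ and for sextic surfaces. We obtain the following result in high level.

\begin{theo}[Theorem \ref{ci:t}]\label{intro-ci:t}
Let $Y$ be the Hilbert scheme of smooth complete intersections of a given dimension and multidegree, and suppose that their Hodge level is at least $4$. For every $K$ and $S$, the $S$-integral points of $Y$ are not Zariski dense. Moreover, there is a dense open $Y^\circ\subseteq Y_\C$, independent of $K$ and $S$, such that the $S$-integral points in $Y^\circ$ define finitely many complex varieties up to isomorphism.
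\end{theo}

\begin{rema}
A hypersurface of dimension $n$ and degree $d\geq 3$ has Hodge level $n-2\lfloor (n+1)/d\rfloor$. Thus Theorem \ref{intro-ci:t} covers the fourfolds of degree at least $6$, and all the degrees $d\geq 3$ when $n\geq 12$. In \cite[Proposition 10.2]{LV20}, non-density is obtained over $\Q$ when $n$ is large and $d$ is large in terms of $n$.
\end{rema}

\subsection{Frobenius tori and null cones}
Let $\frg=\bigoplus_i\frg^i$ be a factor of $\frm$ which is not flat, $G$ its adjoint group and $\mu$ the cocharacter of $G$ defining the grading. The centraliser $L$ of $\mu$ acts linearly on $\frn:=\bigoplus_{i<0}\frg^i$, and $\mu$ determines a stability condition for this action. We write $N(\frg)$ for the codimension of the \textit{null cone}, which is the set of unstable points (Definition \ref{null:d}). We write $d(\frg)$ for the generic rank of the period map of $\frg$. Theorem \ref{intro-main:t} is deduced from a criterion which holds for Lie algebras of any type.

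\begin{theo}[Theorem \ref{criterion:t}]\label{intro-criterion:t}
Let $\frg$ be a factor of $\frm$ which is not flat. If $d(\frg')<N(\frg')$ for every non-flat factor $\frg'$ isomorphic to $\frg$ as a Lie algebra, then the $S$-integral points of $Y$ are not Zariski dense.
\end{theo}

Let us describe the proof. By the lemma of Faltings, we may restrict to integral points with the same semi-simple compatible system. Serre's theorem on \textit{Frobenius tori} then provides a prime $p$ at which the crystalline Frobenius generates a maximal torus $T$ of the \textit{global} Galois group of each of these points, whether or not that group is reductive. This has two consequences. The Hodge cocharacter can be conjugated into $T$, so that the centraliser of Frobenius lies in $L$. Besides, the Hodge filtration gets a coordinate $x\in\frn$ which lies in the Lie algebra of the global Galois group. Semi-simplifying the global representation amounts to taking the limit of $x$ along a cocharacter $\lambda$ of $L$. By purity, the pairing of $\lambda$ with $\mu$ takes opposite values at two conjugate places above $p$. If it is positive at one of them, then $x$ lies in the null cone. If it is zero, then $x$ lies in one of finitely many fibres of the quotient of $\frn$ by $L$. In both cases $x$ belongs to a fixed subvariety of codimension at least $N(\frg)-1$, and the Ax--Schanuel theorem of Bakker and Tsimerman concludes the proof.

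When $\frg$ is wide we prove that
$$d(\frg)\leq \delta<N(\frg),$$
where $\delta$ is essentially the smallest Hodge number of $V$ other than the two extreme ones (Definition \ref{delta:d}). The first inequality is a second application of the Ax--Schanuel theorem. The second one is a computation with representations of a quiver.

\begin{rema}
The general plan, which combines the lemma of Faltings, purity, $p$-adic period maps and the Ax--Schanuel theorem, is that of \cite{LV20}. In [\textit{ibid.}, \S 10] the prime is also chosen after the Galois representation, in order to bound the dimension of the centraliser of Frobenius by that of the centraliser of the Hodge cocharacter. Frobenius tori are used by Ambrosi and D'Addezio in \cite[\S 2.3]{AD22} to show that a subgroup containing a suitable crystalline Frobenius has maximal rank; Lemma \ref{torus:l} is the same argument over a number field. The link between filtered isocrystals and geometric invariant theory is classical, see \cite{Tot96}. The principle that Griffiths transversality makes intersections atypical is due to Baldi, Klingler and Ullmo, \cite{BKU24}, and Khelifa has used it in \cite{Khe} to bound the dimension of period images.
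\end{rema}

\begin{rema}\label{limits:r}
We do not prove non-density for every family, nor the full Shafarevich conjecture. We have not estimated $N(\frg)$ for exceptional Lie algebras, or for $\frsl(V)$ with asymmetric Hodge numbers. The number five cannot be lowered by means of Theorem \ref{intro-criterion:t}, so that Calabi--Yau threefolds are left out (Remark \ref{threefolds:r}). The assumption on the factors isomorphic to $\frg$ is empty when $\frm$ is simple. We need it because we do not know that the $p$-adic comparison isomorphisms at two conjugate places send an \'etale factor to conjugate de Rham factors.
\end{rema}

\subsection{Organization of the paper}
In \S\ref{period:s} we bound the rank of period maps and we recall their $p$-adic counterpart. In \S\ref{criterion:s} we prove Theorem \ref{intro-criterion:t}. In \S\ref{classical:s} we estimate the null cones of wide factors and we deduce Theorem \ref{intro-main:t}. Theorem \ref{intro-ci:t} is proved in \S\ref{shaf:s}.

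\subsection{Notation}
\subsubsection{}
The $S$-integral points of $Y$ are the points of $\calY(\calO_{K,S})$, where $\calY$ is a given model of $Y$ of finite type over $\calO_{K,S}$. To prove that they are not dense we may enlarge $K$ and $S$. By the Chevalley--Weil theorem, we may also replace $Y$ with a geometrically connected finite \'etale cover. Since $Y$ is irreducible, every finite partition of a dense subset has a dense part. We refer to the passage to such a part as \textit{shrinking}.

\subsubsection{}
Let $H$ be a connected linear algebraic group over $\C$ and $\lambda$ a cocharacter of $H$. On every representation of $H$, we denote by $F_\lambda$ the decreasing filtration whose $i$-th step is the sum of the weight spaces of weight at least $i$. We write $P_H(\lambda)$ for the subgroup of those $h$ such that $\lim_{z\to 0}\lambda(z)h\lambda(z)^{-1}$ exists, $U_H(\lambda)$ for the subgroup where the limit is $1$, and $\frp(\lambda)$ for the Lie algebra of $P_H(\lambda)$. If $H$ is semi-simple and $\lambda,\mu$ are commuting cocharacters, $(\lambda,\mu)$ is the Killing form evaluated on their derivatives. The codimension of a closed subset is the smallest codimension of its components.

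\section{Period maps}\label{period:s}

\subsection{Review of monodromy algebras}
We keep the notation of the introduction. The connected algebraic monodromy group of $\V$ is semi-simple and it is a normal subgroup of the generic Mumford--Tate group, \cite{Del71}, \cite{And92}. Hence, at every $y\in Y(\C)$, its Lie algebra is a Hodge substructure of $\End(\V_y)$. The resulting grading of $\frm$ is inner, so that it preserves each simple factor. We write $\frg^i$ for the part of type $(i,-i)$ of a factor $\frg$.

\begin{defi}
Let $\frg$ be a simple factor of $\frm$ with adjoint group $G$, and let $\mu$ be the cocharacter of $G$ which defines the grading. Let $\calF\simeq G/P_G(\mu)$ be the variety of filtrations of $\frg$ conjugate to $F_\mu$. On a small ball $B\subseteq Y(\C)$, the Hodge filtration defines a holomorphic map $\Phi:B\to\calF$, the \textit{period map} of $\frg$. We denote by $d(\frg)$ its generic rank.
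\end{defi}

By Griffiths transversality, $d\Phi$ takes values in the \textit{horizontal bundle}, namely the $G$-invariant subbundle of $T\calF$ with fibre $F^{-1}\frg/F^0\frg$ at $F$.

\begin{theo}[Bakker--Tsimerman]\label{AS:t}
Let $Z\subseteq \calF$ be a Zariski closed subset. If an irreducible analytic component of $\Phi^{-1}(Z)$ is Zariski dense in $Y$, then its codimension in $B$ is at least $\codim Z$.
\end{theo}
\begin{proof}
The orbit of the Hodge filtration under the connected complex monodromy group is the product of the flag varieties of the factors. Apply \cite[Theorem 1.1]{BT19} to the product of $Y$ with the inverse image of $Z$ in this orbit. It shows that a component of smaller codimension lies in a proper weakly special subvariety of $Y$, which is algebraic.
\end{proof}

\begin{coro}\label{AS:c}
If $d(\frg)<\dim\calF$ and $d(\frg)\leq\codim Z$, then no irreducible component of $\Phi^{-1}(Z)$ is Zariski dense in $Y$.
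\end{coro}
\begin{proof}
A dense component $A$ has codimension at least $d(\frg)$. Choose a point of $A$ lying on no other component. Every component of the fibre of $\Phi$ through this point has codimension at most $d(\frg)$ and is contained in $A$. Thus $A$ is a component of a fibre, of codimension $d(\frg)<\dim \calF$. This contradicts Theorem \ref{AS:t} applied to a point of $\calF$.
\end{proof}

\subsection{The rank of a period map}
The first step of the next proof is the argument which bounds the number of equations of a Hodge locus, see \cite[\S 5.3]{Voi03}.

\begin{prop}\label{rank:p}
Let $V$ be a representation of a factor $\frg$ and let $\xi\in V$ be an eigenvector of the grading element. If $\frg^i\xi\neq 0$ for some $i\leq -2$, then $d(\frg)\leq \dim \frg^{-1}\xi$.
\end{prop}
\begin{proof}
The gradings at different points are conjugate. Thus we may work at a point $y\in B$ which is Hodge generic and where $\Phi$ has rank $d(\frg)$. Let $Z\subseteq\calF$ be the orbit of $\Phi(y)$ under the stabiliser of the line $\C\xi$. It is smooth, and its normal space at $\Phi(y)$ is $\bigoplus_{i<0}\frg^i\xi$. Write $c$ for its codimension and set $e:=\dim\frg^{-1}\xi$, so that $e<c$.

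By homogeneity, the map from the horizontal bundle to the normal bundle of $Z$ has constant rank $e$. We can therefore choose local equations $f_1,\dots,f_c$ of $Z$ such that $df_{e+1},\dots,df_c$ annihilate the horizontal bundle along $Z$. If $g_i:=f_i\circ\Phi$, then
$$dg_i\in (g_1,\dots,g_c)\,\Omega^1_B\qquad\text{for } i>e.$$
Let $A$ be an irreducible component of the germ $\{g_1=\dots=g_e=0\}$ at $y$. Along every parametrised curve in $A$ through $y$, the functions $g_{e+1},\dots,g_c$ satisfy a homogeneous linear differential system with zero initial value. Hence they vanish on $A$. We have obtained a germ $A\subseteq\Phi^{-1}(Z)$ of codimension at most $e$.

Let $Y'$ be the smooth locus of the Zariski closure of $A$. As $y$ is Hodge generic, $Y'$ and $Y$ have the same generic Mumford--Tate group. This group normalises the monodromy algebra $\frm'$ of $Y'$, so that $\frm'$ is an ideal of $\frm$. The set $A\cap Y'$ is Zariski dense in $Y'$ and has codimension at most $e<c$. By Theorem \ref{AS:t} for $Y'$ and the closure of $Z$, the factor $\frg$ is not contained in $\frm'$. Therefore $\frm'$ acts trivially on $\frg$, and by the theorem of the fixed part the Hodge filtration of $\frg$ is locally constant on $Y'$. It follows that $\Phi$ is constant on $A$, whence $d(\frg)\leq e$.
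\end{proof}

We recover the following known fact (cf. \cite{BKU24}).

\begin{coro}\label{consecutive:c}
If $\frg$ is not flat, the eigenvalues of the grading element on an irreducible representation of $\frg$ form an arithmetic progression of difference $1$.
\end{coro}
\begin{proof}
Choose a basis of the root system whose elements have non-negative degree. It is enough to prove that these degrees are at most $1$. If a simple root had degree at least $2$, Proposition \ref{rank:p}, applied to the highest weight vector of the corresponding fundamental representation, would give $d(\frg)=0$. The Hodge filtration of $\frg$ would then be stable under $G$, hence trivial.
\end{proof}

\subsection{\texorpdfstring{$p$}{p}-adic period maps}\label{padic:ss}
In this section we suppose that the algebraic monodromy group of $\V$ is connected. We enlarge $S$ so that $\calY$ is smooth, $f$ extends to a smooth projective morphism over $\calY$, and its primitive de Rham cohomology is a locally free direct summand of its de Rham cohomology.

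\subsubsection{}\label{realisations:ss}
For $y\in Y(K)$, let $D_y$ and $V_{y,p}$ be the primitive parts of $H^n_\dR(X_y/K)$ and $H^n_\et(X_{y,\overline K},\Qp)$. A connected semi-simple group which preserves a non-degenerate bilinear form is the pointwise stabiliser of its invariants in the tensor powers. By the global invariant cycle theorem, \cite[Th\'eor\`eme 4.1.1]{Del71}, the monodromy invariants in $\V_y^{\otimes m}\subseteq H^{mn}(X_y^m(\C),\Q)$ are the classes that come from a smooth projective compactification, over $K$, of the $m$-th fibre power of $X\to Y$. The same recipe defines Lie algebras
$$\frm_y^\dR\subseteq \End(D_y)\qquad\text{and}\qquad \frm_y^\et\subseteq\End(V_{y,p}).$$
The first one is horizontal for the Gauss--Manin connection and the second one is Galois stable. The comparison isomorphisms are functorial and compatible with the K\"unneth formula. Therefore, the Betti, de Rham and \'etale versions of $\frm$ correspond to each other under the complex and the $p$-adic comparison isomorphisms.

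\begin{nota}\label{disc:nota}
Let $p$ be an odd prime which splits completely in $K$ and lies below no place of $S$. We fix an isomorphism $\Qpbar\simeq\C$. It identifies the places $v$ above $p$ with the complex embeddings of $K$. We write $\bar v$ for the conjugate of $v$, and $Y_v$ for the complex variety defined by $v$.

Let $y_0\in\calY(\calO_{K,S})$. The points of $\calY(\calO_{K_v})$ congruent to $y_0$ are the $\Qp$-points of a closed polydisc $B_v$. For $y\in\calY(\calO_{K,S})$ the representation $V_{y,p}$ is crystalline at $v$, and its filtered $\varphi$-module is $D_y\otimes K_v$, \cite{Fal89}. As $K_v=\Qp$, the Frobenius $\varphi$ is linear. The horizontal sections of the Gauss--Manin connection converge on $B_v$, and for $y\in B_v$ parallel transport gives an isomorphism $D_y\otimes K_v\simeq D_{y_0}\otimes K_v$ which commutes with $\varphi$ (see \cite[\S 3.3]{LV20}). We use it to identify these spaces, and hence to identify $\frm^\dR_y\otimes_v\C$ with $\frm^\dR_{y_0}\otimes_v\C$. The latter is the monodromy algebra of $Y_v$. For each simple factor $\frg$ of it, the Hodge filtration defines a rigid analytic map $\Phi_v:B_v\to\calF$, defined over a finite extension of $\Qp$.
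\end{nota}

The next statement is a variant of \cite[Lemma 9.3]{LV20}.

\begin{prop}\label{padicAS:p}
Let $Z\subseteq\calF$ be a Zariski closed subset. Suppose that $d(\frg')<\dim\calF$ and $d(\frg')\leq \codim Z$ for every factor $\frg'$ of the monodromy algebra of $Y_v$ which is isomorphic to $\frg$ as a graded Lie algebra. Then the set of $y\in\calY(\calO_{K,S})\cap B_v$ with $\Phi_v(y)\in Z$ is not Zariski dense in $Y$.
\end{prop}
\begin{proof}
Let $k$ be a finite extension of $\Qp$ over which $\frg$, $\calF$ and $Z$ are defined. We may replace $\calY$ with an affine neighbourhood of the reduction of $y_0$. The closed analytic subset $\Phi_v^{-1}(Z)$ of $B_{v,k}$ has finitely many irreducible components. If the statement fails, one of them, say $A$, contains a Zariski dense set of $K$-points. Let $y_1$ be one of these points. The ring $\calO(Y_k)$ injects into the domain $\calO(A)$. By flatness, it also injects into the ring of any irreducible component of the formal germ of $A$ at $y_1$, after extension of scalars to $\Qpbar$. Such a component is Zariski dense in $Y_{\Qpbar}$, because a proper closed subset of $Y_{\Qpbar}$ is contained in one defined over $k$.

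The formal horizontal sections at $y_1$ are power series with coefficients in $K$. Hence, through parallel transport and the isomorphism $\Qpbar\simeq\C$, the formal expansion of $\Phi_v$ at $y_1$ is that of the complex period map $\Phi$ of a factor $\frg'$ as in the statement. Let $Z'$ be the subset of its flag variety corresponding to $Z$. We have seen that no non-zero regular function on $Y_v$ vanishes on the germ of $\Phi^{-1}(Z')$ at $y_1$. Thus one of the components of this germ is Zariski dense, which contradicts Corollary \ref{AS:c}.
\end{proof}

\section{A criterion for non-density}\label{criterion:s}

\subsection{The null cone}
Let $G$ be a simple adjoint group over $\C$ with Lie algebra $\frg$, and let $\mu$ be a non-trivial cocharacter. We write $L$ for its centraliser and $\frn$ for the sum of the negative weight spaces of $\mu$ in $\frg$. The map $x\mapsto \exp(x)F_\mu$ is an $L$-equivariant open immersion $\frn\hookrightarrow\calF$.

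\begin{defi}\label{null:d}
An element $x\in\frn$ is \textit{unstable} if there is a cocharacter $\lambda$ of $L$ such that $x\in\frp(\lambda)$ and $(\lambda,\mu)>0$. The \textit{null cone} $\calN$ is the set of unstable elements, and $N(\frg)$ is its codimension in $\frn$.
\end{defi}

The character $\chi:=\prod_i\det(-|\frg^i)^i$ of $L$ satisfies $\langle\chi,\lambda\rangle=(\lambda,\mu)$. A \textit{semi-invariant of weight} $m\geq 1$ is a polynomial $s$ on $\frn$ such that $s(lx)=\chi(l)^{-m}s(x)$ for all $l\in L$. By the Hilbert--Mumford criterion, in the form of \cite[Proposition 2.5]{Kin94}, $\calN$ is the common zero locus of the semi-invariants. In particular it is closed. It contains $0$, so that $N(\frg)\leq\dim\calF$.

\begin{lemm}\label{fibre:l}
For every $x_1\in\frn$ there is a closed subset $Z(x_1)\subseteq\frn$, of codimension at least $N(\frg)-1$, with the following property. If $x\in\frn$ and $\lambda$ is a cocharacter of $L$ such that $(\lambda,\mu)=0$ and $\lim_{z\to0}\lambda(z)x\in Lx_1$, then $x\in Z(x_1)$.
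\end{lemm}
\begin{proof}
As $(\lambda,\mu)=0$, every semi-invariant takes the same value at $x$ and at the limit. If $x_1\in\calN$, we can thus take $Z(x_1):=\calN$. Otherwise, choose a semi-invariant $s_0$, of weight $m_0$, with $s_0(x_1)\neq0$. We define $Z(x_1)$ by the equations
$$s(x)^{m_0}s_0(x_1)^m=s_0(x)^ms(x_1)^{m_0},$$
where $s$ runs over the semi-invariants and $m$ is the weight of $s$. This set is $L$-stable and it contains the required points. Each of its components is stable under the connected group $L$, hence contains $0$, because $\mu^{-1}$ contracts $\frn$. Each component therefore meets the hypersurface $s_0=0$, and the intersection lies in $\calN$. We deduce that $\dim Z(x_1)\leq\dim\calN+1$.
\end{proof}

\subsection{Maximal tori}\label{tori:ss}
We retain the assumptions of \S\ref{padic:ss}. For $y\in\calY(\calO_{K,S})$ and a prime $\ell$, let $G_{y,\ell}\subseteq\GL(V_{y,\ell})$ be the Zariski closure of the Galois image. For a finite place $v\notin S$, the characteristic polynomial $P_{y,v}$ of the geometric Frobenius on $V_{y,\ell}$ has integer coefficients, is pure of weight $n$, and does not depend on the prime $\ell$ not below $v$. By \cite{KM74}, it is also the characteristic polynomial of the crystalline Frobenius at $v$. We use the following two results.

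\begin{theo}[Faltings, see {\cite[Lemma 2.3]{LV20}}]\label{Faltings:t}
For a fixed $\ell$, the semi-simplifications of the $V_{y,\ell}$, with $y\in\calY(\calO_{K,S})$, fall into finitely many isomorphism classes.
\end{theo}

\begin{theo}[Serre, \cite{Ser81}; see also \cite{Chi92}, \cite{LP92}]\label{Serre:t}
The dimension of the maximal tori of $G_{y,\ell}$ and the kernel of the map from the Galois group to $\pi_0(G_{y,\ell})$ do not depend on $\ell$. If $G_{y,\ell}$ is connected, then for a set of places $v$ of density one the multiplicative group generated by the roots of $P_{y,v}$ has rank equal to this dimension.
\end{theo}

Theorem \ref{Serre:t} does not require semi-simplicity, since passing to the semi-simplification replaces $G_{y,\ell}$ with its quotient by a unipotent normal subgroup. We say that a place $v$ with the stated property is \textit{generic} for $y$. This depends only on the semi-simplification.

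\begin{nota}\label{omega:nota}
Let $p$ and $v$ be as in Notation \ref{disc:nota}. Restricting to the decomposition group at $v$ and applying Fontaine's crystalline functor, we get a fibre functor $\omega_v$ on the representations of $G_{y,p}$ over $\Qpbar\simeq\C$. Let $H_{y,v}\subseteq\GL(D_y\otimes_v\C)$ be its automorphism group. Over an algebraically closed field $\omega_v$ is isomorphic to the forgetful functor, so that $H_{y,v}\simeq G_{y,p}\otimes\C$. The Frobenius $\varphi$ is an element of $H_{y,v}$. The Hodge filtration is an exact tensor filtration of $\omega_v$, hence it is of the form $F_\nu$ for a cocharacter $\nu$ of $H_{y,v}$, \cite[IV.2.4]{Saa72}.
\end{nota}

\begin{lemm}\label{torus:l}
Suppose that $G_{y,p}$ is connected and that $v$ is generic for $y$. Then a power of the semi-simple part of $\varphi$ generates a Zariski dense subgroup of a maximal torus of $H_{y,v}$.
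\end{lemm}
\begin{proof}
A suitable power generates a dense subgroup of a torus of $H_{y,v}$. The dimension of this torus is the rank of the group generated by the eigenvalues of $\varphi$, which are the roots of $P_{y,v}$.
\end{proof}

\begin{lemm}\label{cell:l}
Let $H$ be a connected linear algebraic group over $\C$, not necessarily reductive, $T$ a maximal torus and $\nu$ a cocharacter of $H$. There are a cocharacter $\mu$ of $T$, conjugate to $\nu$, and an element $x\in \Lie U_H(\mu^{-1})$ such that $F_\nu=\exp(x)F_\mu$.
\end{lemm}
\begin{proof}
Write $\nu=h\mu_0h^{-1}$ with $\mu_0$ a cocharacter of $T$, and set $C:=U_H(\mu_0^{-1})P_H(\mu_0)$. The unipotent radical $R$ of $H$ is the product of its intersections with $U_H(\mu_0^{-1})$ and $P_H(\mu_0)$, by \cite[Proposition 2.1.12]{CGP15}. As $R$ is normal, $C$ is the inverse image of the big cell of $H/R$. The translates of the big cell by the Weyl group cover $H/R$. Hence $h=wuh'$, with $w$ in the normaliser of $T$, $u\in U_H(\mu_0^{-1})$ and $h'\in P_H(\mu_0)$. We take $\mu:=w\mu_0w^{-1}$ and $x:=\log(wuw^{-1})$.
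\end{proof}

\subsection{Proof of the criterion}
We need two further standard facts.

\subsubsection{}\label{purity:ss}
Let $\eta$ be a $\Qpbar$-valued character of the Galois group of $K$ which is unramified almost everywhere, crystalline above $p$ and pure of weight $0$. It comes from an algebraic Hecke character of weight $0$, \cite[Chapter III]{Ser68}. Consequently, if $k_v(\eta)$ is the degree in which the Hodge filtration of $\eta$ at $v$ jumps, then $k_v(\eta)+k_{\bar v}(\eta)=0$.

\subsubsection{}\label{Richardson:ss}
Let $G\subseteq\GL_m$ be a reductive subgroup over $\C$ and $R$ a connected reductive group. The homomorphisms $R\to G$ which are $\GL_m$-conjugate to a given one form finitely many $G$-conjugacy classes. This is Richardson's tangent space argument, \cite{Ric67}, applied to a finite tuple generating a dense subgroup of $R$ (see \cite{Slo97}).

\begin{theo}\label{criterion:t}
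Suppose that $\frm$ has a non-flat factor $\frg$ such that $d(\frg')<N(\frg')$ for every non-flat factor $\frg'$ isomorphic to $\frg$ as a Lie algebra. Then $\calY(\calO_{K,S})$ is not Zariski dense in $Y$.
\end{theo}
\begin{proof}
Assume by contradiction that $\Sigma:=\calY(\calO_{K,S})$ is dense. After passing to a finite \'etale cover and enlarging $K$ and $S$, we are in the situation of \S\ref{padic:ss}. By Theorem \ref{Faltings:t}, applied to a prime whose places are in $S$, we may shrink $\Sigma$ so that the polynomials $P_{y,v}$ do not depend on $y\in\Sigma$. Then, for every prime $\ell$, the semi-simplification of $V_{y,\ell}$ does not depend on $y$. By Theorem \ref{Serre:t}, after a finite extension of $K$ all the groups $G_{y,\ell}$ with $y\in\Sigma$ are connected. The primes which split completely in $K$ have positive density. We can thus choose $p$ as in Notation \ref{disc:nota} such that all the places above $p$ are generic for all $y\in\Sigma$.

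Let $v$ be the place corresponding to the inclusion $K\subseteq\C$. We shrink $\Sigma$ so that its points are congruent to a point $y_0\in\Sigma$ modulo $v$ and modulo $\bar v$. Complex conjugation shows that the hypothesis on the factors isomorphic to $\frg$ holds for $Y_{\bar v}$ as well as for $Y_v$.

\textit{Step 1: the choice of a place.} We consider $\frg$ as a factor of $\frm^\dR_{y_0}\otimes_v\C$. For $y\in\Sigma$, the connected group $G_{y,p}$ acts on $\frm^\et_y\otimes\C$ by inner automorphisms, so that it preserves each simple factor. By \S\ref{realisations:ss}, there is a unique factor $\frg_y$ with $\omega_v(\frg_y)=\frg$. The Lie algebra $\omega_{\bar v}(\frg_y)$ is a factor of $\frm^\dR_{y_0}\otimes_{\bar v}\C$ isomorphic to $\frg$. We shrink $\Sigma$ so that it does not depend on $y$.

In the adjoint group of $\frg_y$, choose a parabolic subgroup which is minimal among those containing the image of $G_{y,p}$. It may be the whole group. A cocharacter defining it induces a Galois stable filtration $W_y$ of the Lie algebra $\frg_y$. The image of $G_{y,p}$ in the Levi quotient lies in no proper parabolic subgroup, hence it is reductive. Thus $\gr_{W_y}\frg_y$ is a semi-simple Galois representation. Consider the character
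$$\eta_y:=\bigotimes_i\det(\gr^i_{W_y}\frg_y)^{\otimes i}.$$
It is built from subquotients of $\End(V_{y,p})\otimes\C$, so that it is crystalline above $p$ and pure of weight $0$. By \S\ref{purity:ss} we have $k_v(\eta_y)=-k_{\bar v}(\eta_y)$. We shrink $\Sigma$ so that the sign of $k_v(\eta_y)$ is constant. If it is negative, we replace $v$ with $\bar v$ and $\frg$ with $\omega_{\bar v}(\frg_y)$, which is not flat since $k_{\bar v}(\eta_y)\neq0$. From now on $\frg$ is not flat, and either $k_v(\eta_y)>0$ for all $y\in\Sigma$ or $k_v(\eta_y)=0$ for all $y\in\Sigma$.

\textit{Step 2: linear coordinates.} Let $G$ be the adjoint group of $\frg$ and let $\overline H_y\subseteq G$ be the image of $H_{y,v}$. The Frobenius $\varphi$ does not depend on $y\in\Sigma$. By Lemma \ref{torus:l}, there is an integer $m\geq1$ such that the image $\tau\in G$ of the $m$-th power of its semi-simple part generates a dense subgroup of a torus $T$, which is a maximal torus of $\overline H_y$ for every $y\in\Sigma$. We apply Lemma \ref{cell:l} to $\overline H_y$ and the Hodge filtration. Only finitely many cocharacters of $T$ define a point of $\calF$, so we may shrink $\Sigma$ in such a way that the resulting cocharacter $\mu$ does not depend on $y$. With $L$ and $\frn$ defined by $\mu$, we get
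$$\Phi_v(y)=\exp(x_y)F_\mu,\qquad x_y\in\frn\cap\Lie\overline H_y.$$
The filtration $\omega_v(W_y)$ of $\frg$ is of the form $F_{\lambda_y}$, where $\lambda_y$ is a cocharacter of $G$ such that $\overline H_y\subseteq P_G(\lambda_y)$. After conjugating $\lambda_y$ in this parabolic subgroup, we may assume that it commutes with $T$. It is then a cocharacter of $L$, and $x_y\in\frp(\lambda_y)$. Since $\mu$ is conjugate in $\overline H_y$ to a cocharacter which splits the Hodge filtration, we have
$$k_v(\eta_y)=\langle\eta_y,\mu\rangle=(\lambda_y,\mu).$$

\textit{Step 3: the points $x_y$ lie in a closed subset of codimension at least $N(\frg)-1$, after shrinking $\Sigma$.} If $k_v(\eta_y)>0$, then $x_y\in\calN$ by definition. Suppose that $k_v(\eta_y)=0$.

The semi-simple representation $\gr_{W_y}\frg_y$ is a direct summand of the semi-simplification of $\End(V_{y_0,p})\otimes\C$. In particular, the Galois action on it factors through the reductive quotient of $G_{y_0,p}$. By \S\ref{Richardson:ss}, we may shrink $\Sigma$ so that the $\gr_{W_y}\frg_y$ are all isomorphic as Lie algebras with a Galois action.

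Set $x_y^0:=\lim_{z\to0}\lambda_y(z)x_y$. The cocharacter $\lambda_y$ identifies the Lie algebra $\omega_v(\gr_{W_y}\frg_y)$ with $\frg$. The group $\overline H_y$ acts on it through the projection from $P_G(\lambda_y)$ to the centraliser of $\lambda_y$, and this projection is the identity on $T$. Hence the Hodge filtration becomes $\exp(x_y^0)F_\mu$, and the $m$-th power of the semi-simple part of Frobenius is still $\tau$. For $y,y'\in\Sigma$ we therefore obtain $\gamma\in\Aut(\frg)$ which commutes with $\tau$ and sends $\exp(x^0_y)F_\mu$ to $\exp(x^0_{y'})F_\mu$. As $\gamma$ centralises $T$, it commutes with $\mu$, so that $\gamma x_y^0=x_{y'}^0$. The group $L$ has finite index in the centraliser of $\mu$ in $\Aut(\frg)$. It follows that the points $x^0_y$ lie in finitely many $L$-orbits, and Lemma \ref{fibre:l} proves the claim.

\textit{Step 4: conclusion.} By Step 3, $\Phi_v(\Sigma)$ is contained in a Zariski closed subset $Z\subseteq\calF$ of codimension at least $N(\frg)-1$. Every factor $\frg'$ isomorphic to $\frg$ as a graded Lie algebra satisfies $d(\frg')\leq N(\frg)-1<\dim\calF$. By Proposition \ref{padicAS:p}, the set $\Sigma$ is not dense, which is a contradiction.
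\end{proof}

\section{Null cones of classical Lie algebras}\label{classical:s}

\subsection{Destabilising subspaces}
For a classical Lie algebra, an element of $\frn$ is a representation of the quiver with one vertex for each degree and one arrow $i\to j$ whenever $i>j$. We use the first step of the Harder--Narasimhan filtration of such a representation.

\begin{nota}\label{quiver:nota}
Let $E=\bigoplus_jE_j$ be a finite-dimensional complex vector space graded by $\frac12\Z$. We suppose given a non-degenerate symmetric or alternating form for which $E_i$ is orthogonal to $E_j$ unless $i+j=0$. We write $\frn(E)$ for the space of elements of $\frso(E)$, respectively $\frsp(E)$, which send each $E_j$ into $\bigoplus_{i<j}E_i$. A \textit{subobject} of $x\in\frn(E)$ is a graded subspace stable under $x$. Let $\vartheta$ be an odd function of the degree which is non-negative on positive degrees. For a graded space $W$, we set $\vartheta(W):=\sum_j\vartheta(j)\dim W_j$.

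Let $\alpha=(\alpha_j)$ be the dimension vector of a graded isotropic subspace $U\subseteq E$. We write $\alpha_{>j}:=\sum_{i>j}\alpha_i$ and
\begin{align*}
\beta_j&:=\dim E_j-\alpha_j-\alpha_{-j}\geq0, & n_0&:=\alpha_{>0}-\alpha_0,\\
n_j&:=\alpha_{>j}-\alpha_j+\alpha_{>-j}-\alpha_{-j}\quad\text{for }j>0.
\end{align*}
Finally, we set
$$c(\alpha):=\sum_{j\geq0}n_j\beta_j+\dim(\Lambda^2U)_{>0}-\dim(\Lambda^2U)_0.$$
\end{nota}

\begin{lemm}\label{HN:l}
Suppose that $x\in\frn(E)$ has a subobject on which $\vartheta$ is positive. Among the subobjects on which $\vartheta$ is maximal there is a smallest one, $U(x)$. It is isotropic, and its dimension vector satisfies $n_j\geq0$ for every $j\geq0$.
\end{lemm}
\begin{proof}
Since $\vartheta(W\cap W')+\vartheta(W+W')=\vartheta(W)+\vartheta(W')$, the subobjects on which $\vartheta$ is maximal are closed under intersection. This gives $U:=U(x)$. The orthogonal of a subobject is a subobject with the same value of $\vartheta$, so that $U\subseteq U^\perp$.

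By construction, $\vartheta$ is positive on every non-zero quotient of $U$ by a subobject. Let $Q$ be either a line in degree $0$ with the zero operator, or the sum of two lines in degrees $j$ and $-j$ with an operator which maps the first one onto the second one. As $\vartheta\leq0$ on all the subobjects of $Q$, no non-zero graded map $U\to Q$ commutes with the operators. The commutator thus embeds the space of graded maps $U\to Q$ into the space of maps which strictly lower the degree. The difference between the dimensions of these two spaces is $n_0$, respectively $n_j$.
\end{proof}

\begin{lemm}\label{count:l}
The set of $x\in\frn(E)$ which have an isotropic subobject of dimension vector $\alpha$ has codimension at least $c(\alpha)$ in the symmetric case, and at least $c(\alpha)+n_0$ in the alternating case. If the subobject is required to lie in a nowhere dense closed subset of the variety of graded isotropic subspaces, both bounds increase by $1$.
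\end{lemm}
\begin{proof}
Let $\fru$ be the nilradical of the parabolic subalgebra which stabilises $U$. As a graded space, it is the direct sum of $U\otimes(U^\perp/U)$ and of $\Lambda^2U$, respectively $\mathrm{Sym}^2U$. The elements of $\frn(E)$ which preserve $U$ form a subspace of codimension $\dim\fru_{>0}$, and $U$ moves in a variety of pure dimension $\dim\fru_0$. The space $U^\perp/U$ has the symmetric dimension vector $\beta$. Thus the first summand contributes $\sum_{j\geq0}n_j\beta_j$ to $\dim\fru_{>0}-\dim\fru_0$. Replacing $\Lambda^2U$ with $\mathrm{Sym}^2U$ adds $\alpha_{>0}-\alpha_0$.
\end{proof}

\subsection{Two inequalities}
The general estimate will be reduced to the cases of five and of four degrees.

\begin{lemm}\label{five:l}
Suppose that $E$ has degrees $2,1,0,-1,-2$, with positive dimensions $a,b,k,b,a$, and let $\vartheta(j)=j$. The set of $x\in\frn(E)$ having a subobject with $\vartheta>0$ has codimension greater than $\min(b,k)$.
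\end{lemm}
\begin{proof}
Let $\alpha=(t,q,r,s,u)$ be the dimension vector of $U(x)$, in decreasing order of degree. By Lemmas \ref{HN:l} and \ref{count:l}, it is enough to prove that $c:=c(\alpha)$ is greater than $b$ or greater than $k$. Set $e:=t-u$ and $g:=q-s$. We know that $2e+g\geq1$, that
$$n_0=t+q-r,\qquad n_1=2t+r-s,\qquad n_2=q+r+s-u$$
are non-negative, and that
$$a=\beta_2+t+u,\qquad b=\beta_1+q+s,\qquad k=\beta_0+2r.$$
By definition,
\begin{equation}\label{five:eq}
c=n_0\beta_0+n_1\beta_1+n_2\beta_2+\binom t2+\binom q2-\binom r2+tn_2+q(r-s).
\end{equation}

\textit{Case $s>q$.} Set $f:=s-q\geq1$. Then $t\geq e\geq1$ and $2t-f\geq 2e-f\geq1$. We rewrite \eqref{five:eq} as
\begin{align*}
2c={}&n_0(2\beta_0+r-1)+n_1(2\beta_1+q)+n_2(2\beta_2+u)\\
&+q(2e-f)+ft+e(e+f+r).
\end{align*}
If $r>q$, then $n_1=2t-f+r-q\geq2$, and
$$2c\geq(2\beta_1+2q)+q+f+(1+f+r)>2\beta_1+4q+2f=2b.$$
If $r\leq q$, then $n_0\geq1$ and $n_0+n_1=3t-f\geq2$. As $q+t-n_0=r$, we get
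$$2c\geq2\beta_0+(n_0+n_1)r-n_0+q+t+(2+r)>2\beta_0+4r=2k.$$

\textit{Case $s\leq q$.} Here $g\geq0$, so that $g+e\geq1$ and $t+g\geq1$. Note that $n_0+n_1=3t+g$. We rewrite \eqref{five:eq} as
\begin{align*}
2c&=n_0(2\beta_0+r-1)+n_1(2\beta_1+s)+R,\\
R&:=n_2(2\beta_2+t)+t(g+e)+g(g+r).
\end{align*}
We always have $R\geq g(g+r)$, and we claim that
\begin{equation}\label{R:eq}
R\geq g(g+r)+2s+r+1\qquad\text{if }g\leq2.
\end{equation}
Indeed, if $t=0$ and $g\leq2$, then $g-2u\geq1$ forces $u=0$, so that $\beta_2=a\geq1$. Hence $2\beta_2+t\geq1$ whenever $g\leq2$. The first two terms of $R$ then add up to at least $n_2+t=2s+r+g+e$, which proves \eqref{R:eq}. We distinguish three ranges for $r$.

Suppose that $r>s$. Then $n_1\geq1$ and $2c\geq2\beta_1+(3t+g)s+R$. This is at least $2\beta_1+4s+g(g+1)+2$ if $g\leq2$, and at least $2\beta_1+6s+4g$ if $g\geq3$. Both numbers are greater than $2b=2\beta_1+4s+2g$.

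Suppose that $1\leq r\leq s$. Then $n_0=t+g+s-r\geq1$ and
$$2c\geq2\beta_0+(3t+g)(r-1)+n_1+R.$$
This is at least $2\beta_0+3r+s+2t+g$ if $g\leq2$, and at least $2\beta_0+6r+6$ if $g\geq3$. Both numbers are greater than $2k=2\beta_0+4r$.

Suppose that $r=0$. Then $\beta_0=k$ and $n_0\geq1$, so that $2c\geq2k-1+n_1(2\beta_1+s)+R$. We have $R\geq2$ unless $g=s=0$. In the latter case $n_1=2t\geq2$ and $\beta_1=b\geq1$. Hence $2c>2k$.
\end{proof}

\begin{lemm}\label{four:l}
Suppose that $E$ has degrees $\frac32,\frac12,-\frac12,-\frac32$, with positive dimensions $a,b,b,a$, and let $\vartheta$ be the sign function. Let $\pi$ be a non-scalar endomorphism of $E_{3/2}$. Consider the set of $x\in\frn(E)$ having a subobject $W$ such that $\vartheta(W)>0$ and $\pi(W_{3/2})\subseteq W_{3/2}$. It has codimension at least $\min(a,b)$ in the symmetric case, and at least $\min(a,b)+1$ in the alternating case.
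\end{lemm}
\begin{proof}
Let $\alpha=(t,q,s,u)$ be the dimension vector of $U:=U(x)$. Set $\epsilon:=\vartheta(U)\geq1$ and $g:=q-s$. Since $n_0=t+q\geq1$, the bounds of Lemma \ref{count:l} are larger by at least one in the alternating case. Thus it is enough to show that the bounds for the symmetric case are at least $\min(a,b)$. We have
\begin{align*}
n_{1/2}&=2t-s\geq0, & b&=\beta_{1/2}+2s+g,\\
n_{3/2}&=2s+\epsilon-t\geq0, & a&=\beta_{3/2}+2t+g-\epsilon.
\end{align*}
The contribution of $\Lambda^2U$ to $c:=c(\alpha)$ is $\binom t2+\binom q2+tn_{3/2}-qs$. Therefore
$$2c=2n_{1/2}\beta_{1/2}+2n_{3/2}\beta_{3/2}+\Psi+(\epsilon-1)t+g(g-1),$$
where
$$\Psi:=s(2t-s-1)+t(2s+\epsilon-t).$$
Note that $g(g-1)=2g-2+(g-1)(g-2)\geq 2g-2$. If $t=0$, then $s=0$ and $n_{3/2}\geq1$, so that $c\geq\beta_{3/2}+g-1\geq a$.

Suppose that $t\geq1$. The function $\Psi$ is concave in each of the variables $s$ and $t$. If $t\leq s$, then $n_{3/2}\geq1$, and evaluating at $s=t$ and $s=2t$ we find $\Psi\geq\min(2t^2,3t^2-t)\geq4t-2$. If $t>s$, then $n_{1/2}\geq1$, and evaluating at $t=s+1$ and $t=2s+\epsilon$ we find $\Psi\geq\min(2s^2+2s,3s^2+s)\geq4s$. In both cases
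$$2c\geq2\min(a,b)-2+(\epsilon-1)t+(g-1)(g-2).$$
Hence $c\geq\min(a,b)$, except possibly when $\epsilon=1$ and $g\in\{1,2\}$.

In the remaining case $c\geq\min(a,b)-1$ and $u=t+g-1\geq1$. Since $\epsilon=1$, the function $\vartheta$ is maximal on $W$ and on $W^\perp$. Thus $U\subseteq W\cap W^\perp$, and $\pi(U_{3/2})$ is orthogonal to $U_{-3/2}$. The pairs of mutually orthogonal subspaces of $E_{3/2}$ and $E_{-3/2}$, of dimensions $t$ and $u$, form a flag variety, which is a factor of the variety of graded isotropic subspaces. As $t,u\geq1$ and $\pi$ is not a scalar, the orthogonality condition defines a proper closed subset of it. The last assertion of Lemma \ref{count:l} concludes the proof.
\end{proof}

\subsection{Proof of the main theorem}
Let $\frg\subseteq\End(V)$ be a wide factor of $\frm$. We write $V_j$ for the eigenspace of the grading element with eigenvalue $j$, and $h_j:=\dim V_j$. By Corollary \ref{consecutive:c}, the eigenvalues are $w,w-1,\dots,-w$, where $w\in\frac12\Z$ and $w\geq2$.

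\begin{defi}\label{delta:d}
We set $\delta:=\min_{|j|<w}h_j$, with the following exception. If $\frg=\frso(V)$ and $w\notin\Z$, then $h_{\pm1/2}$ is replaced by $h_{1/2}-1$ in this minimum.
\end{defi}

\begin{prop}\label{upper:p}
We have $d(\frg)\leq\delta$.
\end{prop}
\begin{proof}
Let $0\leq j<w$ be an eigenvalue and let $\xi\in V_{j+1}$ be non-zero. Then $\frg^{-1}\xi\subseteq V_j$. If $\frg$ is $\frsl(V)$ or $\frsp(V)$, then $\frg\xi=V$, so that $\frg^{-2}\xi=V_{j-1}\neq0$. If $\frg=\frso(V)$, then $\frg\xi=\xi^\perp$. This space contains $V_{j-1}$ if $j\neq0$, and it contains $V_{-2}$ if $j=0$. In all cases Proposition \ref{rank:p} gives $d(\frg)\leq h_j$. Finally, if $\frg=\frso(V)$ and $w\notin\Z$, take a non-zero $\xi\in V_{1/2}$. Then $\frg^{-1}\xi$ is a hyperplane of $V_{-1/2}$ and $\frg^{-2}\xi=V_{-3/2}$, whence $d(\frg)\leq h_{1/2}-1$.
\end{proof}

\begin{prop}\label{lower:p}
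We have $N(\frg)\geq\delta+1$.
\end{prop}
\begin{proof}
For a graded subspace $W\subseteq V$, set $\theta(W):=\sum_jj\dim W_j$. Let $\calN'\subseteq\frn$ be the closed cone of the elements which preserve a graded subspace with $\theta>0$. We claim that $\calN\subseteq\calN'$. Let $x\in\frp(\lambda)$ with $(\lambda,\mu)>0$. Write $\lambda_1>\lambda_2>\cdots$ for the eigenvalues of the derivative of $\lambda$ on $V$, and $W^{(i)}$ for the sum of the first $i$ eigenspaces. These subspaces are graded and stable under $x$. The Killing form is a positive multiple of the trace form of $V$, and since $\theta(V)=0$ we have
$$0<\Tr_V(\lambda\mu)=\sum_i(\lambda_i-\lambda_{i+1})\,\theta(W^{(i)}).$$
This proves the claim. We will show that $\calN'$ has codimension at least $\delta+1$.

Suppose first that $\frg=\frsl(V)$. Choose a form on $V$ as in Notation \ref{quiver:nota}, symmetric if $w\in\Z$ and alternating otherwise. Replacing $\frg$ with the Lie algebra of this form does not change $\delta$. Every component of $\calN'$ contains the origin, so that the codimension of $\calN'$ in $\frn$ is at least that of $\calN'\cap\frn(V)$ in $\frn(V)$. We may therefore assume that $\frg$ is $\frso(V)$ or $\frsp(V)$, and $\frn=\frn(V)$.

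For every positive eigenvalue $i$, set
$$\varepsilon_i(W):=\sum_{j\geq i}(\dim W_j-\dim W_{-j}).$$
Then $\theta=\frac12\varepsilon_{1/2}+\sum_{i\geq1}\varepsilon_i$, where the first term is omitted if $w\in\Z$. The sum has at least two terms. Hence, if $\theta(W)>0$, either $\varepsilon_i(W)+\varepsilon_{i'}(W)>0$ for two eigenvalues $1\leq i<i'\leq w$, or $w\notin\Z$ and $\varepsilon_{1/2}(W)>0$. It remains to bound the locus of the elements $x$ which preserve a graded subspace $W$ satisfying a given one of these finitely many inequalities.

We do this by grouping consecutive eigenspaces of $V$ in a symmetric way, which gives a graded space $E$. Discarding the blocks of $x$ between two eigenspaces of the same group, we get a surjective linear map $\frn(V)\to\frn(E)$. A graded subspace of $V$ stable under $x$ is stable under each block of $x$, hence it is a subobject of the image of $x$. Thus it suffices to bound the codimension in $\frn(E)$.

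For the inequality $\varepsilon_i+\varepsilon_{i'}>0$ we take
$$E_2:=\bigoplus_{j\geq i'}V_j,\qquad E_1:=\bigoplus_{i\leq j<i'}V_j,\qquad E_0:=\bigoplus_{|j|<i}V_j.$$
These spaces are non-zero, the last two have dimension at least $\delta$, and $\varepsilon_i+\varepsilon_{i'}$ is the function $\vartheta$ of Lemma \ref{five:l}. That lemma gives the bound $\delta+1$.

For the inequality $\varepsilon_{1/2}>0$ we take $E_{3/2}:=\bigoplus_{j\geq3/2}V_j$ and $E_{1/2}:=V_{1/2}$, and we let $\pi$ be the projector of $E_{3/2}$ onto $V_w$. Since $w\geq\frac52$, this projector is not a scalar and $\dim E_{3/2}\geq h_{3/2}+h_w\geq\delta+1$. Besides, $\dim E_{1/2}$ is at least $\delta+1$ in the symmetric case and at least $\delta$ in the alternating case. Lemma \ref{four:l} gives the bound $\delta+1$.
\end{proof}

\begin{theo}\label{main:t}
Suppose that $\frm$ has a wide factor $\frg$, and that every factor isomorphic to $\frg$ as a Lie algebra is wide or flat. Then $\calY(\calO_{K,S})$ is not Zariski dense in $Y$. In particular, this holds if $\V$ has full monodromy and Hodge level at least $4$.
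\end{theo}
\begin{proof}
By Propositions \ref{upper:p} and \ref{lower:p}, every wide factor $\frg'$ satisfies $d(\frg')<N(\frg')$, so that Theorem \ref{criterion:t} applies. For the last assertion, take $V=\V_{y,\C}$. The grading element acts on $V^{a,b}$ as $(a-b)/2$. By Corollary \ref{consecutive:c} its eigenvalues are consecutive, hence there are at least five of them and $\frm$ is wide.
\end{proof}

Here, as in the introduction, full monodromy is understood in the range where the orthogonal or symplectic Lie algebra is simple.

\begin{rema}\label{threefolds:r}
Let $\frg=\frsp(V)$ with Hodge numbers $(1,k,k,1)$, as for a family of Calabi--Yau threefolds. An element $x\in\frn$ which kills a non-zero vector of $V_{1/2}$ is unstable. For a given vector this amounts to $k+1$ linear conditions, and the line that it spans moves in a space of dimension $k-1$. Hence $N(\frg)\leq2$, while $d(\frg)$ can be equal to $k$. Theorem \ref{criterion:t} applies here only if $d(\frg)=1$.
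\end{rema}

\section{An application to the Shafarevich conjecture}\label{shaf:s}

\subsection{Finiteness outside the Hodge locus}
Theorem \ref{main:t} places no condition on the dimension of the base, so that it applies to every subvariety with the same monodromy. The other subvarieties are controlled by the following result.

\begin{theo}[{\cite[Theorem 1.5]{BKU24}}]\label{BKU:t}
Suppose that the adjoint group of the generic Mumford--Tate group of $\V$ is simple, with complex Lie algebra $\frm$, and that $\frm^i\neq0$ for some $i\geq3$. Consider the irreducible subvarieties of $Y_\C$ on which the period map is not constant and whose generic Mumford--Tate group is smaller than that of $Y_\C$. Their union is a proper Zariski closed subset of $Y_\C$.
\end{theo}

\begin{coro}\label{finite:c}
Suppose that $\V$ has full monodromy and Hodge level at least $4$. There is a dense open $Y^\circ\subseteq Y_\C$ with the following property. For every finite extension $K'\subseteq\C$ of $K$ and every finite set of places $S'$, the $S'$-integral points in $Y^\circ$ are contained in finitely many irreducible subvarieties on which the period map is constant.
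\end{coro}
\begin{proof}
The generic Mumford--Tate group contains the connected monodromy group and is contained in the group of similitudes of the polarisation. As there are at least five Hodge numbers, $\frm^3\neq0$. Thus Theorem \ref{BKU:t} applies, and we let $Y^\circ$ be the complement of the closed subset that it provides.

Let $Y'$ be an irreducible component of the Zariski closure of the $S'$-integral points in $Y^\circ$. It is defined over $K'$ and geometrically irreducible. Suppose that the period map is not constant on $Y'$. Since $Y'$ meets $Y^\circ$, it has the same generic Mumford--Tate group as $Y$. The monodromy algebra of a resolution $Y''\to Y'$ is then a non-zero ideal of $\frm$, hence it is $\frm$. The integral points of $Y'$ in the open subset where the resolution is an isomorphism lift to rational points of $Y''$. By properness, these are integral points of a suitable model. This contradicts Theorem \ref{main:t} for $Y''$.
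\end{proof}

\subsection{End of the proof}

\begin{theo}\label{ci:t}
Let $\calY$ be the Hilbert scheme over $\Z$ of smooth complete intersections of a given dimension and multidegree, and let $Y$ be its generic fibre. Suppose that their Hodge level is at least $4$. Then $\calY(\calO_{K,S})$ is never Zariski dense in $Y$. Moreover, there is a dense open $Y^\circ\subseteq Y_\C$ such that, for every number field $K\subseteq\C$ and every finite set of places $S$, the points of $\calY(\calO_{K,S})\cap Y^\circ$ define finitely many complex varieties up to isomorphism.
\end{theo}
\begin{proof}
The variety $Y$ is smooth and geometrically connected, see \cite{JL17}. The primitive cohomology of a complete intersection is the vanishing cohomology of a Lefschetz pencil of complete intersections of the same type. By \cite[\S 4.4]{Del80}, the monodromy group of such a pencil is absolutely irreducible, and it is either finite or Zariski dense in the symplectic or orthogonal group. The finite case occurs only in even dimension, and the intersection form is then definite. The non-zero primitive Hodge numbers of a complete intersection are consecutive, \cite{Del73}, so that there are at least five of them and the Hodge--Riemann relations exclude this case. Thus the universal family has full monodromy, and the first assertion follows from Theorem \ref{main:t}.

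Let $Y^\circ$ be as in Corollary \ref{finite:c} and let $Y'\subseteq Y_\C$ be a subvariety on which the period map is constant. Complete intersections of positive Hodge level satisfy the infinitesimal Torelli theorem, \cite{Fle86}. Therefore the Kodaira--Spencer map vanishes on each stratum of a finite stratification of $Y'$ by smooth connected subvarieties. The fibres over a stratum are then isomorphic, and this concludes the proof.
\end{proof}

\end{document}
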